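\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}

\newcommand{\cp}{{\mathbb C}{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\xx}{\mathcal X}
\newcommand{\cc}{\mathcal C}
\newcommand{\oo}{\mathcal O}
\newcommand{\rr}{\mathcal R}
\newcommand{\dd}{\partial}
\newcommand{\nd}{\#_{\operatorname{disks}}}
\newcommand{\pd}{P^{\operatorname{disks}}}
\newcommand{\ddd}{\Delta^{\operatorname{disks}}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Log}{\operatorname{Log}}

\begin{document}
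\title{A cone theorem for holomorphic membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a cone theorem for holomorphic membranes on the tori produced by any projective degeneration with a toric component. For monotone tori it determines the Newton polytope of the disk potential in $H_2(X,L)$, whose projection to $H_1(L)$ was found by Galkin and Mikhalkin. This polytope computes the number of sections of every line bundle. We also prove a converse: a monotone torus comes from a toric degeneration if and only if a neck around it can be stretched through K\"ahler structures.
\end{abstract}

\maketitle

\section{Introduction}
A Lagrangian torus $L$ in a closed symplectic $2n$-manifold $X$ is monotone if the areas of its membranes are positively proportional to their Maslov indices. In this case each class $\beta\in H_2(X,L)$ of Maslov index 2 carries a symplectic invariant, the number $\nd(\beta)$ of holomorphic disks of this class through a point of $L$, see \cite{EP}. The classes with $\nd(\beta)\neq0$ span a polytope
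$$\pd(L)\subset H_2(X,L;\R).$$
If we first add up the numbers for classes with the same boundary, we get a coarser invariant, the Newton polytope $\ddd(L)\subset H_1(L;\R)$.

Galkin and Mikhalkin \cite[Theorem 1]{GM} considered the tori obtained by a $\Q$-Gorenstein smoothing of a normal toric Fano variety. Extending the work of Nishinou, Nohara and Ueda \cite{NNU}, they identified $\ddd(L)$ with the fan polytope of the central fiber. Related statements under similar hypotheses are proved in \cite{BGM,CKKP}. More is known in special geometries. Potentials of almost toric four-manifolds are computed in \cite{VW}, and for cluster varieties the polytopes cut out by a superpotential are known in many cases to be Newton--Okounkov bodies \cite{GHKK,RW,Jo}. We strengthen the theorem of \cite{GM} in three directions.

First, we remove its hypotheses. The general fiber may be any projective manifold, and the torus need not be monotone. The central fiber may be reducible, non-normal and not $\Q$-Gorenstein. We only ask that one of its components be toric. The divisors avoiding the open orbit of this component span a cone $\cc$, and holomorphic membranes are confined to the dual cone $\cc^\vee$. Theorem \ref{thm-cone} says that \emph{every extremal ray of $\cc^\vee$ of positive Maslov index is spanned by an integral class of Maslov index 2, and exactly one holomorphic disk of this class passes through a general point of the torus}. This is a counterpart of Mori's cone theorem for curves with boundary. The positivity condition cannot be dropped, see Example \ref{exa-sharp}.

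Second, for monotone tori we find the whole polytope $\pd(L)$. By Theorem \ref{thm-mono} it is the slice of $\cc^\vee$ at Maslov index 2. It has dimension $n+b_2(X)-1$, the polytope of \cite{GM} is its $n$-dimensional projection, and for every line bundle $E$ on $X$
$$h^0(X,E)=\#\{a\in H^2(X,L;\Z)\ |\ a\mapsto c_1(E),\ a\ge0\text{ on }\pd(L)\}.$$

Third, the degeneration does not have to be given in advance. Suppose that a neighborhood of a monotone torus, however small, can be stretched to $(\C^\times)^n$ by compatible integrable complex structures. By Theorem \ref{thm-conv} the torus then comes from a $\Q$-Gorenstein smoothing of the toric variety with fan polytope $\ddd(L)$. This condition is also necessary. We do not know whether all monotone tori in Fano manifolds satisfy it, and we do not compute the numbers $\nd(\beta)$ away from the vertices of $\pd(L)$.

Several tools are borrowed. Sections are produced by the $L^2$-estimate \cite{De}, with metrics glued by the maximum construction used by Witt Nystr\"om \cite{WN}. Integrality is obtained by Thurston's argument for integer-valued norms \cite{Th}. Disks are lifted to a torus bundle as in the work of Cho and Oh \cite{CO}, cf.\ also \cite{Kim}. The passage from an analytic limit to a limit in the Hilbert scheme follows the pattern of Donaldson and Sun \cite{DS}.

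In Section 2 we introduce necks and the cone $\cc$. In Section 3 we study the boundary of this cone. Section 4 contains the theorems and examples.

\section{Degenerations and their necks}
\subsection{Necks}
Throughout the paper $n\ge2$ and $T\subset\C$ is a disk around $0$. Put
$$U=(\C^\times)^n,\quad U_r=\{|\Log z|<r\},\quad L_0=\Log^{-1}(0),\quad \Omega=\bigwedge_{j=1}^n\frac{dz_j}{z_j},$$
where $\Log z=(\log|z_1|,\dots,\log|z_n|)$. Unless stated otherwise, convergence on $U$ means $C^\infty$-convergence on compact sets. The \emph{weight} of a Hermitian metric in a frame $e$ is $-\log|e|^2$. We normalize $d^c$ so that $dd^c$ of the weight represents the first Chern class.

\begin{defn}
Let $t$ run over a subset of $T\smallsetminus\{0\}$ accumulating at $0$. A \emph{neck} is a collection of connected projective $n$-manifolds $X_t$ with holomorphic open embeddings $U_{r(t)}\subset X_t$, where $r(t)\to\infty$ as $t\to0$. A \emph{framed bundle} is a collection of holomorphic line bundles on the $X_t$ with holomorphic frames over $U_{r(t)}$.
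\end{defn}

We are free to decrease $r(t)$, provided that it still tends to infinity. Sections of a framed bundle are functions on $U_{r(t)}$, so we may speak of their convergence on $U$.

Fix framed bundles $E_1,\dots,E_\rho$, $\rho\ge1$, with frames $e_1,\dots,e_\rho$. Put
$$\Lambda=\Z^\rho\oplus\Z^n,\qquad N=\rho+n.$$
For $d\in\Z^\rho$ the bundle $E^d=\bigotimes E_j^{d_j}$ has the frame $e^d$. For $a=(d,u)\in\Lambda$ we denote by $E^a$ the same bundle with the frame $z^ue^d$.

\begin{defn}\label{def-alg}
These data, together with a class $\kappa\in\Lambda$, form an \emph{algebraic neck} if the following conditions hold.
\begin{enumerate}
\item For each $d$ the spaces $H^0(X_t,E^d)$ have bases converging to a basis of a space $V_d$ of Laurent polynomials.
\item There are isomorphisms $K_{X_t}^{-1}\cong E^\kappa$ under which $\Omega^{-1}$ converges to $1$.
\end{enumerate}
\end{defn}

Let $S\subset\Lambda$ be the semigroup of those $a$ for which $E^a$ has global sections converging to $1$. Equivalently, $(d,u)\in S$ if $z^u\in V_d$. Let $\cc\subset\Lambda_\R$ be the closed convex cone spanned by $S$. It is an analogue of the global Okounkov cone of \cite{LM}. Denote the dual cone by $\cc^\vee\subset\Lambda^*_\R$ and put
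$$P=\{\beta\in\cc^\vee\ |\ \beta(\kappa)=1\}.$$
We call $(d,u)$ an \emph{exponent} if $z^u$ occurs in some element of $V_d$. In general an exponent need not lie in $S$.

\subsection{Classes of membranes}
Let $L_t\subset X_t$ be tori converging to $L_0$ in the $C^\infty$-topology. They are totally real for small $t$. A \emph{membrane} is a map of a compact oriented surface to $X_t$ with boundary in $L_t$. The bundle $E^a$ is trivialized along $L_t$, so it has a relative Chern class. This gives a homomorphism
\begin{equation}\label{eq-lambda}
\Lambda\to H^2(X_t,L_t;\Z),
\end{equation}
and each membrane $B$ acquires a class $[B]\in\Lambda^*$. If the sections $s_t$ of $E^a$ converge to $1$, then for small $t$ and all $B$
\begin{equation}\label{eq-int}
[B](a)=B\cdot\{s_t=0\}.
\end{equation}
For $u\in\Z^n$ we have $[B](u)=\langle u,\dd B\rangle$. The form $\Omega$ has constant phase on $L_0$, so the Maslov index of $B$ is $2[B](\kappa)$. Accordingly we write $\mu(\beta)=2\beta(\kappa)$ for $\beta\in\Lambda_\R^*$.

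\subsection{Toric components}
\begin{defn}\label{def-tc}
Let $\xx\subset\cp^m\times T$ be an irreducible closed analytic subset whose projection $p$ to $T$ is smooth over $T\smallsetminus\{0\}$, with connected $n$-dimensional fibers $X_t$. We call $\xx$ a \emph{degeneration with a toric component} if $X_0$ contains $U$ as a Zariski open subset so that the following conditions hold.
\begin{enumerate}
\item Along $U$ the space $\xx$ is smooth and $p$ is a submersion.
\item The embedding $U\subset\cp^m$ is given by $x_j=c_jz^{u_j}$, with $c_j\in\C$, $u_j\in\Z^n$, $c_0=1$ and $u_0=0$.
\end{enumerate}
We denote by $\Delta$ the convex hull of the $u_j$ with $c_j\neq0$.
\end{defn}

The smoothings of toric varieties considered in \cite{GM} are of this kind, since their total spaces are analytic by the Remmert--Stein theorem. Every projective manifold $X$ has such degenerations: take a weighted blow-up of a point of $X\times\{0\}$ in $X\times T$, with weight one for $t$.

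Any orbit of the compact torus in $U$ becomes $L_0$ after a translation of $z$. Symplectic parallel transport of $L_0$ along a path in $T$ gives tori $L_t\to L_0$ that are Lagrangian for the Fubini--Study form. These are the tori of \cite{GM}.

We shrink $T$ whenever necessary. By relative GAGA we may treat $\xx$ as a projective scheme over the ring $\oo=\C\{t\}$ of convergent power series. Put $\KK=\oo[1/t]$. Choose any Weil divisors $D_1,\dots,D_\rho$ on the normalization of $\xx$ such that, on the generic fiber, the bundles $E_j=\oo(D_j)$ generate a group containing the hyperplane bundle and the canonical bundle.

\begin{prop}\label{prop-neck}
The fibers $X_t$ and the bundles $E_j$ form an algebraic neck, in which the embeddings, frames and bases depend holomorphically on $t$. The coordinate $x_0$ defines a class $h\in S$, and
$$h+\Int\Delta\subset\Int\cc.$$
\end{prop}
\begin{proof}
Normalization changes nothing near $U$ or over $t\neq0$, so we assume that $\xx$ is normal. The functions $z_i$ are Laurent monomials in the ratios $x_j/x_0$ with $c_j\ne0$. Hence they extend to a neighborhood of $U$, and $(z,t)$ is a coordinate system near each compact subset of $U$. This gives the neck.

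Let $g$ be the product of the $x_j$ with $c_j\neq0$. Then $U$ is open and closed in $X_0\cap\{g\neq0\}$. The restriction of $\oo(\pm D_j)$ to $U$ is an algebraic line bundle, and so is trivial. Extend a generator by zero to $X_0\cap\{g\ne0\}$ and multiply it by a high power of $g$. The result extends to $X_0$. By Serre vanishing it lifts to a section $\tau_j^\pm$ of $\oo(\pm D_j)(l)$ on $\xx$, for some $l>0$. This section has no zeros on $U$. Put $e_j=\tau_j^+/x_0^l$.

In the frame $e^d$, a non-zero section of $E^d$ over the generic fiber has the form $t^k(f+O(t))$ near $U$, where $f\neq0$ is a Laurent polynomial. The sections with $k\ge0$, together with zero, form an $\oo$-module $\rr_d$. It is free of finite rank, because evaluation at finitely many points $z$ embeds it into a free module. The limit map is injective on $\rr_d/t\rr_d$. By base change, a basis of $\rr_d$ restricts to a basis of $H^0(X_t,E^d)$ for small $t\neq0$. This gives the first condition of Definition \ref{def-alg}.

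The rational sections $\Omega^{-1}$, $\tau_j^\pm$ and $x_j$ (for $c_j\ne0$) have neither zeros nor poles near $U$ once they are normalized by a power of $t$. Their limits are invertible Laurent polynomials, that is, monomials. For $\Omega^{-1}$ this gives $\kappa$ and the second condition. The $x_j$ give classes $h+u_j\in S$, so the fiber of $\cc$ over the image $\bar h\in\Z^\rho$ of $h$ contains $h+\Delta$. The $\tau^\pm_j$ show that $\bar h$ is interior to the image of $\cc$ in $\R^\rho$. The last claim follows by convexity.
\end{proof}

In this situation $S$ consists of the classes of the effective divisors, in the linear systems $|E^d|$, whose closures in $\xx$ avoid $U$.

\section{Divisors avoiding the neck}
\subsection{Adjoint sections}
We use the following form of the $L^2$-estimate \cite[Th\'eor\`eme 5.1]{De}. Let $F$ be a line bundle on a projective $n$-manifold, with a singular metric whose weights satisfy $i\dd\bar\dd\Phi\ge\Theta$ for a smooth semipositive form $\Theta$. Let $v$ be a $\bar\dd$-closed $F$-valued $(n,1)$-form, with $\Theta>0$ on its support. Then $v=\bar\dd w$ with
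\begin{equation}\label{eq-l2}
\int|w|^2e^{-\Phi}\le\int|v|^2_\Theta\, e^{-\Phi},
\end{equation}
provided that the right-hand side is finite.

\begin{lem}\label{lem-adj}
Let $F$ and $G$ be framed bundles on a neck. Let $g_t$ be sections of $G$ converging to a Laurent polynomial $g$ with non-zero constant term. There is $\epsilon_0>0$, depending only on $g$, with the following property.

Suppose that $0\le\epsilon<\epsilon_0$ is rational and that the $\Q$-line bundles $F\otimes G^{-\epsilon}$ have singular metrics of semipositive curvature, whose weights $\phi_t$ converge locally uniformly on $U$ to a continuous function
$$\phi\ge 2\eta|\Log z|-\mathrm{const},\qquad \eta>0.$$
Then $K\otimes F$, with $K$ framed by $\Omega$, has sections converging to $1$.
\end{lem}
\begin{proof}
Let $W$ be the span of the monomials occurring in $g$. The multiplicities of the non-zero elements of $W$ at points of $U$ are bounded by some $q\ge1$. Put $\epsilon_0=1/q$.

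If holomorphic functions $f_k$ converge to a non-zero $f\in W$, then $|f_k|^{-2\epsilon}\to|f|^{-2\epsilon}$ in $L^1_{\rm loc}$. Indeed, by Weierstrass preparation $f_k$ is locally a uniformly invertible function times a monic polynomial of degree at most $q$ in one variable. H\"older's inequality then bounds the local integrals of $|f_k|^{-2\epsilon'}$ for $\epsilon<\epsilon'<1/q$, which gives uniform integrability. In particular, $\int_{U_1}|f|^{-2\epsilon}$ is bounded on the unit sphere of $W$. Here and below we integrate against the Haar measure. All multiplicative translates of $g$ lie in $W$ and have the same constant term, so their norms are bounded from below. Covering $U_{R+1}$ by $O(R^n)$ translates of $U_1$, we get
\begin{equation}\label{eq-lct}
\lim_{t\to0}\int_{U_{R+1}}|g_t|^{-2\epsilon}=O(R^n).
\end{equation}

Put $\psi=\eta\sqrt{1+|\Log z|^2}$ and fix $R\ge1$. Choose $C$ so that $\phi-C<\psi$ on $\overline{U}_{R+2}$, and then $R'>R+2$ so that $\phi-C>\psi$ near $\dd U_{R'}$. For small $t$ these inequalities hold for $\phi_t$ as well. So we may replace $\phi_t-C$ by $\max(\psi,\phi_t-C)$ on $U_{R'}$, keeping the curvature semipositive. Adding $\epsilon\log|g_t|^2$, we get a singular metric on $F$ of semipositive curvature whose weight on $U_{R+2}$ is
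$$\Phi_t=\psi+\epsilon\log|g_t|^2.$$

Let $\chi$ be a function of $\Log z$ with gradient at most $2$, equal to $1$ on $U_R$ and supported in $U_{R+1}$. Let $e$ be the frame of $F$. Apply \eqref{eq-l2} to $v=\bar\dd(\chi\,\Omega\otimes e)$, where $\Theta$ is $i\dd\bar\dd\psi$ cut off outside $U_{R+1}$. The Hessian of $\psi$ in the variables $\Log z$ is at least $\eta(1+|\Log z|^2)^{-3/2}$, and $\psi\ge\eta R$ on the support of $v$. By \eqref{eq-lct} the solutions $w_t$ satisfy
$$\limsup_{t\to0}\int|w_t|^2e^{-\Phi_t}=O(R^{n+3}e^{-\eta R}).$$
The section $\chi\,\Omega\otimes e-w_t$ is holomorphic on $X_t$. On a fixed domain $U_r$ with $r<R$, the section $w_t$ is holomorphic and $\Phi_t$ is bounded from above independently of $R$. Therefore $w_t\to0$ on $U$ if we let $R$ tend to infinity sufficiently slowly as $t\to0$.
\end{proof}

For the rest of this section we fix an algebraic neck with $\Int\cc\ne\emptyset$.

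\begin{prop}\label{prop-shift}
Let $a\in\Lambda$.
\begin{enumerate}
\item If $a\in\Int\cc$, then $a-\kappa\in S$.
\item If $b$ is an exponent and $a-\epsilon b\in\Int\cc$ for all small $\epsilon>0$, then $a-\kappa\in S$.
\end{enumerate}
\end{prop}
\begin{proof}
The first claim is the case $b=0$ of the second. Since $b$ is an exponent, $G=E^b$ has sections converging to a Laurent polynomial with non-zero constant term. Take a small rational $\epsilon>0$. Every rational point of $\Int\cc$ has a multiple in $S$. Apply this to the points obtained by moving $a-\epsilon b$ slightly along the coordinate axes of $\Z^n$. We get $k,l>0$ and sections $s_j^\pm$ of $E^{k(a-\epsilon b)}$ converging to $z_j^{\pm l}$, $j=1,\dots,n$. Now use Lemma \ref{lem-adj} with $F=E^a$ and $\phi_t=\frac1k\log\sum|s_j^\pm|^2$.
\end{proof}

\subsection{Extremal rays of positive Maslov index}
\begin{prop}\label{prop-int}
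Every extreme point $\beta$ of $P$ belongs to $\Lambda^*$, and the face $\cc\cap\beta^\perp$ has dimension $N-1$.
\end{prop}
\begin{proof}
A point $a\in\Int\cc$ is a positive proper function on $P$, so it attains a minimum $\nu(a)$ there. We claim that $\nu(a)$ is the largest $s$ with $a-s\kappa\in\cc$. Clearly this $s$ satisfies $0<s\le\nu(a)$. As $a-s\kappa\in\dd\cc$, some non-zero $\gamma\in\cc^\vee$ has $s\gamma(\kappa)=\gamma(a)>0$. Rescaling $\gamma$ to a point of $P$ gives $\nu(a)\le s$.

If $a\in\Lambda\cap\Int\cc$, then $\nu(a)\in\Z$. Otherwise $a-\lfloor\nu(a)\rfloor\kappa$ would be an interior lattice point, and Proposition \ref{prop-shift} would let us subtract $\kappa$ once more.

For such $a$, let $P_0$ be the compact face of $P$ where the minimum is attained. For each $b\in\Lambda$, the formula for the directional derivative of a support function gives
$$\min_{P_0}b=\lim_{k\to\infty}\bigl(\nu(ka+b)-\nu(ka)\bigr)\in\Z.$$
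By the same argument, this integrality property passes from $P_0$ to the face of $P_0$ minimizing any given lattice vector. Minimizing the vectors of a basis one after another, we arrive at a point of $P_0\cap\Lambda^*$. As $a$ varies in a compact subset of $\Int\cc$, its minimizers stay bounded. By homogeneity and continuity, $\nu$ is thus locally on $\Int\cc$ the minimum of finitely many elements of $P\cap\Lambda^*$.

Let $\beta$ be an exposed point of $P$. Choose $b\in\Lambda_\R$ vanishing at $\beta$ and positive on $P\smallsetminus\{\beta\}$. If $\gamma\in\cc^\vee$ is not proportional to $\beta$, then for small $\delta>0$ the vector $\beta+\delta\gamma$ is a positive multiple of a point of $P\smallsetminus\{\beta\}$. Hence $\gamma(b)>0$. Since $\cc^\vee$ has a compact base, $a=b+\delta\kappa$ lies in $\Int\cc$ for small $\delta>0$. Its only minimizer is $\beta$. Therefore $\beta\in\Lambda^*$ and $\nu=\beta$ near $a$. The points $a'-\beta(a')\kappa$, with $a'$ near $a$, lie in $\cc$ and fill an open subset of $\beta^\perp$.

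Finally, the exposed points are dense among the extreme points \cite[Theorem 18.6]{Ro}. They are integral, so every extreme point is exposed.
\end{proof}

\begin{prop}\label{prop-facet}
Let $\beta$ be an extreme point of $P$.
\begin{enumerate}
\item We have $\beta(b)\ge0$ for every exponent $b$.
\item There is a basis $a_1,\dots,a_N$ of $\Lambda$, contained in $S$, with $\beta(a_i)=0$ for $i<N$ and $\beta(a_N)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a primitive lattice vector $a$ in the relative interior of the facet $\cc\cap\beta^\perp$. Near $a$ the cone $\cc$ coincides with the half-space $\beta\ge0$. If an exponent had $\beta(b)<0$, Proposition \ref{prop-shift}(2) would give $a-\kappa\in S$. This is impossible, since $\beta(a-\kappa)=-1$.

Now let $b\in\Lambda$ be any vector with $\beta(b)\ge0$. For large $k$ we have $ka+b+\kappa\in\Int\cc$, and so $ka+b\in S$. Since $N\ge3$, we may choose $b$ so that $a,b$ are part of a basis of $\Lambda\cap\beta^\perp$. Replacing $a$ by $ka+b$, we may thus assume that $a\in S$. Complete $a_1=a$ to a basis with the required values of $\beta$, and add large multiples of $a$ to the other basis vectors.
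\end{proof}

\begin{coro}\label{coro-mono}
Suppose that $\kappa\in\Int\cc$. Then $P$ is a lattice polytope, $\cc^\vee$ is the cone over $P$, and each $V_d$ is spanned by the monomials $z^u$ with $(d,u)\in\cc$.
\end{coro}
\begin{proof}
If $a\in\cc\cap\Lambda$, then $a+\kappa\in\Int\cc$, so $a\in S$. In particular $\cc\ne\Lambda_\R$, because $V_0=\C$. Thus $P$ is a compact base of $\cc^\vee$, and its extreme points are integral. By Proposition \ref{prop-facet}(1) all exponents lie in $\cc$.
\end{proof}

\section{Holomorphic disks and extremal rays}
Fix a degeneration with a toric component, bundles $E_j$ as in Proposition \ref{prop-neck}, and any tori $L_t\to L_0$. By a \emph{disk through $q\in L_t$} we mean a holomorphic map of the unit disk with boundary in $L_t$ and with a marked boundary point sent to $q$, up to reparametrization. We call it \emph{regular} if its linearized Cauchy--Riemann operator is surjective on the sections vanishing at the marked point.

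\begin{thm}\label{thm-cone}
The cone $\cc^\vee$ has the following properties.
\begin{enumerate}
\item If $\beta\notin\cc^\vee$, then for small $t$ no holomorphic membrane, of any genus, has its class in $\R_{>0}\beta$.
\item Every extremal ray of $\cc^\vee$ on which $\mu>0$ is spanned by a class $\beta_i\in\Lambda^*$ with $\mu(\beta_i)=2$. Thus
$$\cc^\vee=\bigl(\cc^\vee\cap\{\mu\le0\}\bigr)+\sum_i\R_{\ge0}\beta_i.$$
\item For each $i$ and all sufficiently small $t$, at most one disk of class $\beta_i$ passes through any point of $L_t$. For the points of a dense open subset of $L_t$ this disk exists and is regular.
\end{enumerate}
\end{thm}
\begin{proof}
If $\beta\notin\cc^\vee$, then $\beta(a)<0$ for some $a\in S$. So (1) follows from \eqref{eq-int} and positivity of intersections. The cone $\cc^\vee$ contains no lines, and hence is spanned by its extremal rays. So (2) follows from Proposition \ref{prop-int}. We prove (3) for $\beta=\beta_i$ in three steps.

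\emph{Step 1: functions extend across a divisor.}
Let $\hat X_t\to X_t$ be the principal $(\C^\times)^\rho$-bundle whose regular functions of weight $d$ are the sections of $E^d$. The frames identify its part over the neck with an open subset of the torus $\operatorname{Hom}(\Lambda,\C^\times)$. The $\oo$-algebra $\rr=\bigoplus\rr_d$ consists of families of functions on $\hat X_t$, and
$$\rr/t\rr=\bigoplus V_d\subset\C[\Lambda].$$
Take the basis $a_1,\dots,a_N$ of Proposition \ref{prop-facet}, and homogeneous elements $y_1,\dots,y_N\in\rr$ converging to the corresponding characters. The maps $y:\hat X_t\to\C^N$ converge to an isomorphism of $\operatorname{Hom}(\Lambda,\C^\times)$ with $(\C^\times)^N$. Put $A=\{\frac12<|\zeta|<2\}\subset\C$. For small $t$ we get right inverses
$$\Psi_t:A^N\to\hat X_t,$$
which in the neck coordinates are holomorphic in $t$, also at $t=0$.

Let $f\in\rr'=\rr[1/(y_1\cdots y_{N-1})]$. By Proposition \ref{prop-facet}(1), the limit of $f\circ\Psi_t$ is a Laurent polynomial $f_0$ without negative powers of the last variable. Hence $f_0(y)\in\rr'$ and $(f-f_0(y))/t\in\rr'$. Repeating this, we see that no Taylor coefficient of $f\circ\Psi_t$ in $t$ contains a negative power of $y_N$. So the Laurent expansion of $f\circ\Psi_t$ in $y_N$ has no negative part. Thus, for small $t$, this function extends holomorphically to
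$$A'=A^{N-1}\times\{|y_N|<2\}.$$

\emph{Step 2: the map $\Psi_t$ extends outside codimension two.}
Let $E^d$ be very ample on the general fibers. Choose $\sigma\in\rr_d$ whose divisor on the generic fiber has no common component with that of $y_N$. The divisor $\{y_N=0\}$ in the torus bundle over the generic fiber is empty or has dimension $N-1$. So the $N$ functions $y_1,\dots,y_{N-1},\sigma$ are algebraically dependent on each of its components. Multiplying suitable powers of these relations, we find a non-zero polynomial $Q$ over $\KK$ with
$$Q(y_1,\dots,y_{N-1},\sigma)=y_Nf,\qquad f\in\rr[1/t].$$
By the choice of $\sigma$ we may cancel any power of the last variable dividing $Q$. So we assume that $Q(y_1,\dots,y_{N-1},0)\ne0$. Compose the relation with $\Psi_t$, extend it to $A'$ by Step 1, and set $y_N=0$. We see that, for small $t\neq0$, the function $\sigma\circ\Psi_t$ does not vanish identically on $A^{N-1}\times\{0\}$.

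We also need to control the points with $y_N\neq0$. By Step 1, every fixed element of $\rr$ extends to $A'$ for small $t$. Let $Z_d\subset A'$ be the common zero set of the extensions of a basis of $\rr_d$. We claim that it has codimension at least two. Choose $\sigma_1,\sigma_2\in\rr_d$ without common components on the generic fiber. The locus $\{\sigma_1=\sigma_2=0\}$ is not seen by $\{\sigma_1=0\}$ at its generic points, so the argument above applies with $\sigma_1,\sigma_2$ in place of $y_N,\sigma$, and with any $N-1$ of the functions $y_i$. For each $k$ it gives a relation
$$Q_k\bigl((y_i)_{i\neq k},\sigma_2\bigr)=\sigma_1f_k,\qquad Q_k\bigl((y_i)_{i\ne k},0\bigr)\neq0 .$$
For small $t\ne0$, any $N-1$ of the coordinates therefore satisfy a non-trivial polynomial relation on $Z_d$. On a hypersurface some $N-1$ of the coordinates are independent, so the claim follows.

Choose finitely many very ample degrees $d$ generating $\Z^\rho$, and let $Z$ be the union of the sets $Z_d$. The sections of these degrees define a closed embedding
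$$\hat X_t\subset\prod_d\bigl(H^0(X_t,E^d)^*\smallsetminus\{0\}\bigr).$$
Hence $\Psi_t$ extends to a holomorphic map from $A'\smallsetminus Z$ to this product. By analytic continuation it takes values in $\hat X_t$ and satisfies $y\circ\Psi_t=\operatorname{id}$. In particular it is an open embedding.

\emph{Step 3: disks.}
Put $\hat L_t=L_t\times(S^1)^\rho\subset\hat X_t$. The map $y$ embeds $\hat L_t$ as a torus $L'_t\subset\C^N$ converging to the standard torus $(S^1)^N$. Consider the disks in $\C^N$ whose boundaries have winding numbers $(0,\dots,0,1)$. For the standard torus, the maximum principle shows that they are the disks $\zeta\mapsto(\lambda_1,\dots,\lambda_{N-1},\zeta)$ with $|\lambda_i|=1$. They are regular, and exactly one passes through each point.

The same holds for $L'_t$ with small $t$. Indeed, diffeomorphisms converging to the identity take $L'_t$ to the standard torus, and turn the problem into a small perturbation of the complex structure. Our class has the smallest positive area, so there is no bubbling. Gromov compactness and the implicit function theorem then apply. They also show that the resulting family of disks is $C^1$-close to the standard family.

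So these disks lie in $A'$ and foliate a real submanifold $Y$, of dimension $N+1$, which is $C^1$-close to $(S^1)^{N-1}\times\{|y_N|\le1\}$. They are parametrized by a torus of dimension $N-1$. We claim that almost all of them miss $Z$. Decompose $Z$ into countably many complex submanifolds $Z'$, of dimension at most $N-2$, and let $\pi:Y\to(S^1)^{N-1}$ be the projection to the space of disks. At a point of $Z'\cap Y$ the real vector space $H=TZ'\cap TY$ satisfies $\dim d\pi(H)\le N-2$. To see this, divide $\C^N$ by the tangent line of the disk. The image of $TY$ is a totally real subspace of $\C^{N-1}$, and it meets the image of $TZ'$, a complex subspace of dimension at most $N-2$, in real dimension at most $N-2$. Now apply the area formula for the coarea of the Lipschitz map $\pi$ on the sets $Z'\cap Y$ as follows. The set of points of $Z'\cap Y$ at which $Z'$ is not tangent to the disk is locally contained in a submanifold of $Y$ with tangent space $H$, of dimension at most $N-2$, so its image under $\pi$ has measure zero. At the remaining points $Z'\cap Y$ is locally contained in a smooth submanifold $Y'\subset Y$ with tangent space $H$ at the given point. If $\dim(TZ'\cap TY)=\dim Y'$ at a nearby point of $Z'\cap Y$, then $TY'=TZ'\cap TY$ there, provided that $Y'$ is cut out by some of the equations of $Z'$, as we may assume. Such a point is critical for $\pi|_{Y'}$. Sorting the points by $\dim H$ and using Sard's theorem proves the claim. The disks meeting $Z$ form a closed set, so those missing it form a dense open set.

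Finally we return to $X_t$. A disk $B$ through $q$ has a unique lift $\hat B$ to $(\hat X_t,\hat L_t)$ through a given point $\hat q$ over $q$. To construct it, trivialize the bundle over the disk and solve the Dirichlet problem for the logarithms of the moduli of the fiber coordinates. By \eqref{eq-int}, the class of $B$ is $\beta$ exactly when $y\circ\hat B$ has winding numbers $(0,\dots,0,1)$. The disk $y\circ\hat B$ determines the boundary of $\hat B$, and hence $B$. This proves uniqueness.

Conversely, if the disk through $y(\hat q)$ misses $Z$, then its image under $\Psi_t$ is a regular disk in $\hat X_t$. It projects to a disk of class $\beta$ through $q$. The projection is regular too, since its linearized problem is a quotient of the one upstairs. The points $q$ obtained in this way form a dense open subset of $L_t$.
\end{proof}

Suppose now that the tori $L_t$ are Lagrangian and monotone for the Fubini--Study form $\omega$. Then $X_t$ is a Fano manifold. So it is simply connected and $\operatorname{Pic}(X_t)=H^2(X_t;\Z)$. After a finite base change, a basis of this group is defined over the generic fiber. We take it for $E_1,\dots,E_\rho$. These bundles are trivial on $L_t$, so the exact sequence of the pair shows that \eqref{eq-lambda} is an isomorphism. Thus $\Lambda^*$ is $H_2(X_t,L_t)$ modulo torsion, and we consider classes of disks in this group. The numbers $\nd(\beta)$ may be taken modulo 2, as in \cite{GM}, or in $\Z$ after a choice of spin structure.

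\begin{thm}\label{thm-mono}
If the tori $L_t$ are monotone, then for all small $t$
$$\pd(L_t)=\{\beta\in\cc^\vee\ |\ \mu(\beta)=2\}.$$
This is a lattice polytope of dimension $n+b_2(X_t)-1$, and $\nd=\pm1$ at its vertices. The class of every holomorphic membrane is a non-negative linear combination of the vertices. For every line bundle $E$ on $X_t$,
$$h^0(X_t,E)=\#\{a\in H^2(X_t,L_t;\Z)\ |\ a\mapsto c_1(E),\ a\ge0\text{ on }\pd(L_t)\}.$$
\end{thm}
\begin{proof}
Put $\theta=d^c\log\sum|x_j/x_0|^2$. For any membrane $B$, Stokes' formula gives
\begin{equation}\label{eq-area}
\int_B\omega=[B](h)+\int_{\dd B}\theta.
\end{equation}
As $t\to0$, the class of $\theta|_{L_t}$ tends to
$$u_*=\frac{\sum|c_j|^2u_j}{\sum|c_j|^2}\in\Int\Delta.$$
By monotonicity the relative class of $\omega$ is $\lambda\kappa$. The constant $\lambda>0$ is determined by the absolute classes, so it does not depend on $t$. Hence $\lambda\kappa=h+u_*$, and $\kappa\in\Int\cc$ by Proposition \ref{prop-neck}.

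By Corollary \ref{coro-mono}, the cone $\cc$ is spanned by finitely many elements of $S$. Applying \eqref{eq-int} to them, we see that for small $t$ all holomorphic membranes have their classes in $\cc^\vee$. So $\pd(L_t)\subset P$. By Theorem \ref{thm-cone}, each vertex of $P$ is represented by a single regular disk through a general point. Its count is therefore $\pm1$, and $\pd(L_t)=P$.

If $a$ and $-a$ both lie in $S=\cc\cap\Lambda$, then the bundle $E^a$ is trivial, and $a=0$ because $V_0=\C$. So $\cc$ contains no lines and $\dim P=N-1$.

The right-hand side of the last formula, for $E=E^d$, is $\dim V_d$ by Corollary \ref{coro-mono}. It equals $h^0(X_t,E^d)$ once $t$ is small in terms of $d$. In a smooth family of Fano manifolds the number of sections of a line bundle is constant \cite{Siu,dFH}. So the formula holds for all $d$ simultaneously.
\end{proof}

The theorem of \cite{GM} is obtained by projection, and requires neither normality nor the $\Q$-Gorenstein condition.

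\begin{corollary}\label{coro-gm}
If in addition $U$ is dense in $X_0$, then
$$\ddd(L_t)=\{\alpha\ |\ \langle u-u_*,\alpha\rangle\ge-\lambda\text{ for all }u\in\Delta\}.$$
\end{corollary}
\begin{proof}
The slice $\{u\ |\ h+u\in\cc\}$ contains $\Delta$. By Theorem \ref{thm-mono} its volume is $\deg X_t/n!$. This is also the volume of $\Delta$, since $X_0$ is the closure of $U$ and has multiplicity one. So the slice equals $\Delta$. As $h=\lambda\kappa-u_*$, duality shows that the right-hand side is the image of $P$ in $H_1(L_t;\R)$. Therefore it contains $\ddd(L_t)$.

To exclude cancellation at its vertices, apply Theorem \ref{thm-cone} with $\rho=1$, taking for $E_1$ the ample generator of $\operatorname{Pic}(X_t)\cap\Q c_1$. For this choice, the polytope $P$ is replaced by its image in $H_1(L_t;\R)$. So each vertex of the image is the boundary class of exactly one disk of Maslov index 2 through a general point, and this disk is regular.
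\end{proof}

For the monotone orbit of a normal toric Fano variety, the right-hand side is the convex hull of the primitive inward normals of $\Delta$. This is the fan polytope. (The opposite sign convention is used in \cite{GM}.)

We turn to the converse. Let $L$ be a Lagrangian torus in a closed connected symplectic $2n$-manifold $(X,\omega)$, with $\omega=\mu/2$ on $H_2(X,L)$.

\begin{defn}
The torus $L$ is \emph{K\"ahler stretchable} if there are $\omega$-compatible integrable complex structures $J_t$, for a sequence $t\to0$, and a neck in the manifolds $X_t=(X,J_t)$ with the following property. In the coordinates of the neck, $L$ converges to $L_0$ and $\omega$ converges to an $(S^1)^n$-invariant K\"ahler form $\omega_0$ on $U$.
\end{defn}

The volume of $\omega_0$ may be arbitrarily small, and nothing is assumed about the behavior of $J_t$ outside the neck.

\begin{thm}\label{thm-conv}
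The torus $L$ is K\"ahler stretchable if and only if $(X,L)$ is symplectomorphic to a $\Q$-Gorenstein smoothing of a normal toric Fano variety with its monotone orbit. In this case the fan polytope of the toric variety is $\ddd(L)$, and Theorem \ref{thm-mono} applies to this smoothing.
\end{thm}
\begin{proof}
Given a smoothing, parallel transport identifies all the pairs $(X_t,L_t)$ along a path, and Proposition \ref{prop-neck} provides the neck. The last sentence follows from Corollary \ref{coro-gm}. So we assume that $L$ is stretchable and construct a smoothing.

\emph{Step 1: the anticanonical metric.}
The form $\omega_0$ is invariant and vanishes on $L_0$. Hence $\omega_0=dd^c\psi_0$ for a strictly convex function $\psi_0$ of $\Log z$. We normalize it to have its minimum on $L_0$, so that $\psi_0\ge\eta|\Log z|-\mathrm{const}$ for some $\eta>0$.

Choose a metric on $K_{X_t}^{-1}$ with curvature $\omega$, and let $\phi_t$ be its weight in the frame $\Omega^{-1}$. On the Stein manifold $U_r$ the image of $dd^c$ on smooth real functions is the closed space of exact real $(1,1)$-forms. By the open mapping theorem, $\phi_t-\psi_0$ is pluriharmonic up to a term tending to zero. Thus on $U_r$
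$$\phi_t=\psi_0+2\operatorname{Re}g_t+\langle\ell_t,\Log z\rangle+o(1),$$
with $g_t$ holomorphic and $\ell_t\in\R^n$. For any membrane $B$ we have $\int_{\dd B}d^c\phi_t=\omega(B)-\mu(B)/2=0$. Every loop in $L$ bounds a membrane, since $X_t$ is Fano. Therefore $\ell_t\to0$.

Letting $r$ grow slowly, we get frames $e^{g_t}\Omega^{-1}$ in which the weights converge to $\psi_0$. Apply Lemma \ref{lem-adj} to $F=K^{-1}$, with $G$ trivial and $\epsilon=0$. The sections of $K\otimes F$ are constants, so a constant multiple of $e^{-g_t}$ converges to $1$. After rescaling the metrics we thus have $\phi_t\to\psi_0$.

Take $\rho=1$, $E_1=K^{-1}$ with the frame $\Omega^{-1}$, and $\kappa=(1,0)$. The weights on $E^{(d+1,u)}$ converge to $(d+1)\psi_0-2\langle u,\Log z\rangle$. By Lemma \ref{lem-adj}, we have $(d,u)\in S$ whenever $2|u|<\eta(d+1)$. In particular $\kappa\in S\cap\Int\cc$.

\emph{Step 2: the neck is algebraic along a subsequence.}
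Let $f_t$ be sections of $K^{-d}$, $d\ge0$, of norm one in $L^2(L_0)$. We claim that a subsequence converges to a Laurent polynomial. Choose sections $s_0\to1$ of $K^{-1}$ and $s_j\to z_j$ of $K^{-l}$, for some large $l$. Put $w_t=f_t/s_0^d$. By Kodaira vanishing and Riemann--Roch, $h^0(X_t,K^{-k})$ is a polynomial in $k\ge0$ of degree $n$, independent of $t$. Counting dimensions, we find non-zero polynomials $Q_t$ of bounded degree with
$$Q_t(s_1/s_0^l,\dots,s_n/s_0^l,w_t)=0.$$
Normalizing them and passing to a subsequence, we get $Q_t\to Q\neq0$. Let $q(z)$ be the leading coefficient of $Q(z,w)$ in $w$.

Let $Y\subset U\smallsetminus\{q=0\}$ be compact and connected, and suppose that it contains at least half of $L_0$ by measure. For large $M$ the polynomial $Q$ has no zeros on $Y\times\{|w|=M\}$. So for small $t$ either $|w_t|<M$ on all of $Y$ or $|w_t|>M$ on all of $Y$. The second case contradicts the normalization of $f_t$. Thus the $w_t$ are locally uniformly bounded outside $\{q=0\}$, and by the maximum principle on all of $U$. A subsequence converges to a holomorphic function $w$ with $Q(z,w)=0$. The function $qw$ is integral over $\C[z]$, so it has polynomial growth and is a Laurent polynomial. Then $w$ is rational and holomorphic on $U$. This proves the claim.

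Apply the claim to orthonormal bases for all $d$ and take a diagonal subsequence. The neck becomes algebraic, and $S$ can only grow.

\emph{Step 3: the degeneration.}
We have $V_0=\C$ and $V_d=0$ for $d<0$. By Corollary \ref{coro-mono}, $\cc$ is the cone over a rational polytope $\{1\}\times\Delta$ with $0\in\Int\Delta$, and $\bigoplus V_d=\C[\cc\cap\Lambda]$. Choose $k$ so that the $k$-th Veronese subring is generated by $V_k$ and $K^{-k}$ is very ample on all $X_t$. The latter is possible by Matsusaka's theorem. Choose numbers $c_u>0$, for $u\in k\Delta\cap\Z^n$, with $c_0=1$ and $\sum c_u^2u=0$. Embed $X_t$ into a projective space by sections $x_u\to c_uz^u$. The limits embed the normal toric variety $X_\Delta$. In every degree the ideals of $X_t$ converge to the ideal of $X_\Delta$, being the kernels of linear maps with a surjective limit. So $X_t\to X_\Delta$ in the Hilbert scheme.

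Let $\mathcal B$ be a small irreducible representative of a local branch of the Hilbert scheme at $b_0=[X_\Delta]$ containing infinitely many $[X_t]$. The smooth fibers $X_b$ are parametrized by the complement $\mathcal B^*$ of a proper analytic subset. It is connected, so all these fibers are Fano manifolds embedded by $K^{-k}$. Take a holomorphic map $T\to\mathcal B$ sending $0$ to $b_0$ and all other points to $\mathcal B^*$. The induced family $\xx$ is flat with normal fibers, hence normal. The sum of $kK_\xx$ and the hyperplane class is linearly equivalent to a vertical divisor. Such a divisor is principal, since the fibers are reduced and irreducible. So $\xx$ is a $\Q$-Gorenstein smoothing of $X_\Delta$, and $X_\Delta$ is Fano.

\emph{Step 4: the torus.}
For $b\in\mathcal B$, monomials in the $x_u/x_0$ identify an open subset of $X_b$ with $U_1$. There the form
$$\theta_b=\tfrac1k\,d^c\log\sum|x_u/x_0|^2$$
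is a primitive of the rescaled Fubini--Study form $\omega_b$. It is close to $\theta_{b_0}$, which restricts to zero on $L_0$ by the choice of the $c_u$. By the theorems of Moser and Weinstein, there is a torus $L_b$, $C^1$-close to $L_0$, on which $\theta_b$ is exact. It is unique up to Hamiltonian isotopy and can be chosen locally continuously in $b$. By \eqref{eq-area}, the relative class of $\omega_b$ is $\frac1k[x_0=0]$, which is locally constant on $\mathcal B^*$. So Moser's theorem shows that all the pairs $(X_b,L_b)$, $b\in\mathcal B^*$, are symplectomorphic. Parallel transport in $\xx$ preserves the periods of $\theta_b$, so the transport of $L_0$ is one of these tori.

Now let $b=[X_t]$ with $t$ small. The K\"ahler forms $(1-s)\omega+s\omega_b$, $0\le s\le1$, have the primitives $(1-s)d^c\phi_t+s\theta_b$. These are uniformly close to the forms $(1-s)d^c\psi_0+s\theta_{b_0}$, which restrict to zero on $L_0$. The same argument gives a path of Lagrangian tori from $L$ to $L_b$, along which the relative class of the symplectic form stays equal to $\kappa$. Hence $(X,\omega,L)$ is symplectomorphic to $(X_b,\omega_b,L_b)$. Finally, $L_0$ is monotone in $X_\Delta$, because parallel transport preserves the area and the Maslov index of membranes in the smooth locus.
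\end{proof}

\begin{exa}
The cone over the del Pezzo surface of degree six has two smoothings, $(\cp^1)^3$ and the flag threefold. As noted in \cite{GM}, their tori have the same polytope $\ddd$, a hexagonal pyramid. It leaves undetermined the coefficient $c$ at the center of the hexagon, which is known to be $3$ and $2$ respectively.

In multihomogeneous coordinates the first smoothing is
$$\xi_1\eta_1\zeta_1-\xi_2\eta_2\zeta_2=tw,$$
where $w$ has degree $(1,1,1)$. At $t=0$ this equation defines a toric ring with the same Hilbert function as for $t\neq0$. So this ring is $\bigoplus V_d$, and the seven variables span $\cc$. A point of $\cc^\vee$ assigns non-negative weights to the variables so that the two monomials have equal weights. There are ten extremal rays. One is supported on $w$, and each of the others on one variable from each monomial. Thus $\pd$ is a pyramid over the product of two triangles. Three of its vertices project to the center of the hexagon.

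The second smoothing is given by $\sum_{i=1}^3\xi_i\eta_i=0$ and $\xi_1\eta_1-\xi_2\eta_2=tw$. In the same way $\pd$ is a pyramid over a cube, and two of its vertices project to the center. In both cases Theorem \ref{thm-mono} exhibits the $c$ disks separately, each at its own vertex.
\end{exa}

\begin{exa}\label{exa-sharp}
The equation
$$\xi_1\eta_1^2-\xi_2\eta_2^2=tw,$$
with $w$ of degree $(1,2)$, degenerates $\cp^1\times\cp^1$ to the cone over the rational normal quartic. This degeneration is not $\Q$-Gorenstein. As above, the five variables span $\cc$. By adjunction, $\kappa$ is the sum of their classes minus the class of $\xi_1\eta_1^2$. The primitive generators of the extremal rays of $\cc^\vee$ have the following non-zero weights:
\begin{gather*}
w=1;\qquad(\xi_1,\xi_2)=(1,1);\qquad(\xi_1,\eta_2)=(2,1);\\
(\eta_1,\xi_2)=(1,2);\qquad(\eta_1,\eta_2)=(1,1).
\end{gather*}
The first four have Maslov index 2. By Theorem \ref{thm-cone}, each is represented by one disk through a general point.

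The last one has Maslov index 0, and for small $t$ no positive multiple of it is the class of a holomorphic disk. Indeed, on the lift of such a disk the functions $\xi_1,\xi_2,w$ would have no zeros. Then neither factor in
$$\bigl(\sqrt{\xi_1}\,\eta_1-\sqrt{\xi_2}\,\eta_2\bigr)\bigl(\sqrt{\xi_1}\,\eta_1+\sqrt{\xi_2}\,\eta_2\bigr)=tw$$
could vanish. But on the boundary one of the factors is close to $2\sqrt{\xi_1}\,\eta_1$, which has positive winding number. Thus the condition $\mu>0$ in Theorem \ref{thm-cone} cannot be weakened to $\mu\ge0$.
\end{exa}

\end{document}
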